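\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\Dirac}{\mathcal D}
\newcommand{\del}{\partial}
\newcommand{\zb}{{\bar z}}

\title{The optimal H\"older exponent for singular Fueter sections in a three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal regularity, near their zeros, of Fueter sections on a $3$-manifold with values in the moduli space of centered charge one $\mathrm{SU}(n)$ instantons. These solve the limiting equation of the Seiberg--Witten equations with $n$ spinors. When $n=2$ they are the $\ZZ_2$ harmonic spinors, whose least order of vanishing is $1/2$. We prove that for every $n$ the norm of a Fueter section is H\"older continuous with exponent $\sqrt2-1$, and that this exponent is optimal as soon as $n\ge3$. The extremal singularity is an isolated zero carrying a Dirac monopole of unit charge, and its tangent cone is unique up to the obvious symmetries.
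\end{abstract}

\section{Introduction}
Let $(M^3,g)$ be a connected, oriented Riemannian three-manifold with spinor bundle $\cS$, and let $E$ be a Hermitian bundle of rank $n$ over $M$ with a unitary connection $B$. Suppose that $Z\subsetneq M$ is closed, and that $L$ is a Hermitian line bundle over $M\setminus Z$ with a unitary connection $A$. For a section $\Psi$ of $\cS\otimes E\otimes L$, write $\mu(\Psi)$ for the trace-free part of the endomorphism $\Psi\Psi^*$ of $\cS$, and consider the equations
\begin{equation}\label{fueter}
\Dirac_{A\otimes B}\Psi=0,\qquad \mu(\Psi)=0 .
\end{equation}
We call $(Z,L,A,\Psi)$, or just $\Psi$, a {\bf Fueter section} if $\Psi$ is a smooth, nowhere vanishing solution of \eqref{fueter} on $M\setminus Z$, and the extension of $|\Psi|$ by zero is locally H\"older continuous on $M$ with some exponent. The name comes from the correspondence in \cite{Haydys}. The hyperk\"ahler cone $\mu^{-1}(0)/\mathrm U(1)$ is the completed moduli space of framed, centered $\mathrm{SU}(n)$ instantons of charge one on $\RR^4$, and \eqref{fueter} is the nonlinear Dirac equation for sections of a bundle with this fiber.

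Haydys and Walpuski \cite{HW} proved that a diverging sequence of Seiberg--Witten monopoles with $n$ spinors on a closed three-manifold subconverges, after renormalization, to a Fueter section; see \cite{WZ} for an extension to other equations. Fueter sections also govern the bubbling of $G_2$ instantons along associative submanifolds \cite{Walpuski}. In both settings the behavior of $\Psi$ near $Z$ is a basic analytic difficulty.

Much is known when $n=2$. The connection $A$ is then flat if $B$ is an $\mathrm{SU}(2)$ connection, and $\Psi$ is a $\ZZ_2$ harmonic spinor. Taubes \cite{Taubes} developed the theory of their zero sets and tangent cones, and Zhang \cite{Zhang} proved that $Z$ is rectifiable; for recent work on the regularity of the branching locus see \cite{LPZ}. The lowest possible order of vanishing is that of $z^{1/2}$. This follows by dimension reduction, as in the work of Simon and Wickramasekera \cite{SW} on two-valued harmonic functions: a tangent cone either vanishes along a ray or is a polynomial.

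For $n\ge3$ the connection is curved, the equation is nonlinear, and this dichotomy fails. The H\"older exponent in \cite{HW} is not explicit, and we know of no explicit exponent in this range. It is natural to ask what the optimal one is, and in particular whether it is still $1/2$, or degenerates as $n\to\infty$. Neither turns out to be the case. Throughout we write
\[
\gamma_*=\sqrt2-1 .
\]

The argument has two parts. The first concerns {\bf cones}, by which we mean Fueter sections on Euclidean $\RR^3$, with $E=\CC^n$ and $B$ trivial, which satisfy $\rho\nabla_{\del_\rho}\Phi=\gamma\Phi$ for some $\gamma>0$. Here $\rho=|x|$, and $\gamma$ is called the degree. If $\Phi$ does not vanish on $S^2$, its {\bf charge} $d$ is the degree of $L|_{S^2}$. In Section 3.3 we construct, for each $m\ge2$, a cone $\Phi_m$ with $n=m+1$, degree $\sqrt m-1$ and charge $m-1$.

\begin{theorem}\label{cones}
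Let $\Phi$ be a cone of degree $\gamma$. If $\Phi$ vanishes somewhere on $S^2$, then $\gamma\ge1/2$. Otherwise
\[
(\gamma+1)^2\ \ge\ \max\{2,\ 1+|d|\}.
\]
Equality holds here if and only if $d\neq0$ and $\Phi$ agrees with $\Phi_{|d|+1}$ up to a gauge transformation, a constant factor, a linear isometric embedding of $\CC^{|d|+2}$ in $\CC^n$, and complex conjugation. In particular, every cone has degree at least $\gamma_*$.
\end{theorem}

The second part deduces the optimal regularity on an arbitrary three-manifold. No assumption is made about the structure of $Z$.

\begin{theorem}\label{main}
Let $\Psi$ be a Fueter section. On each compact subset of $M$ there is a constant $C$ such that
\begin{equation}\label{gradient}
|\nabla\Psi|\le C\,|\Psi|^{-\sqrt2}\qquad\text{off } Z .
\end{equation}
Consequently $|\Psi|^{1+\sqrt2}$ is locally Lipschitz, and $|\Psi|\in C^{0,\sqrt2-1}_{\rm loc}(M)$.

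This exponent cannot be improved for any $n\ge3$. Every closed oriented three-manifold carries a smooth metric, a smooth $\mathrm{SU}(n)$ connection and a Fueter section with exactly two zeros, near which $|\Psi|=\operatorname{dist}(\cdot,Z)^{\sqrt2-1}$.
\end{theorem}

The sections which arise as limits of monopoles have the further property that $L$ extends over $Z$. Theorem \ref{main} applies to them, and we show that they even satisfy a strictly better estimate. We do not determine the best exponent within this smaller class.

The main step is the bound $(\gamma+1)^2\ge2$ for cones of charge zero, where topology gives nothing. We encode a cone by two orthogonal line subbundles of $\CC^n$ over $S^2$, as in the theory of harmonic sequences \cite{BW,BJRW}, although the maps here need not be harmonic. Their second fundamental forms satisfy a new Dirac system. To this system we apply a Gauss--Bonnet argument of the kind used by B\"ar \cite{Bar} for eigenspinors on surfaces.

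Section 2 sets up the frequency function and a compactness theorem. These follow Almgren \cite{Almgren}, Taubes \cite{Taubes} and \cite{HW}; we include proofs because our sections are not assumed to be limits of monopoles. Section 3 proves Theorem \ref{cones} and Section 4 proves Theorem \ref{main}. The final section returns to the Seiberg--Witten equations.

\section{Background}
We collect here the identities and estimates that are used below. The real inner product is written $\langle\cdot,\cdot\rangle$, and $\Delta=\operatorname{div}\nabla$.

\subsection{The equations}
Let $c_1,c_2,c_3$ denote Clifford multiplication by a local orthonormal frame, and put $c_{jk}=c_jc_k+\delta_{jk}$. Thus $c_{jk}=-c_{kj}$ is either zero or $\pm c_l$ for some $l$. Repeated indices are summed. The equations \eqref{fueter} are equivalent to
\begin{equation}\label{cjk}
c_{jk}\nabla_k\Psi=\nabla_j\Psi,\qquad \langle i\,c_{jk}\Psi,\Psi\rangle=0 .
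\end{equation}
If $\Psi=(\psi_1,\psi_2)$ in an orthonormal frame of $\cS$, the second equation says that $\psi_1$ and $\psi_2$ are Hermitian orthogonal and have the same length.

Applying $\nabla_k$ to the second equation in \eqref{cjk} and using the first gives
\begin{equation}\label{horizontal}
\langle i\nabla_j\Psi,\Psi\rangle=0 .
\end{equation}
Hence $L^{-1}$ is identified, as a bundle with connection, with the line subbundle of $\cS\otimes E$ spanned by $\Psi$. The gauge invariant section $\Psi\otimes\Psi^*$ of $\operatorname{End}(\cS\otimes E)$ therefore determines $(L,A,\Psi)$. By smooth convergence of Fueter sections we mean smooth convergence of this section.

Differentiating \eqref{horizontal} and antisymmetrizing, we get
\begin{equation}\label{curvature}
i(F_A)_{jk}|\Psi|^2=2\langle i\nabla_j\Psi,\nabla_k\Psi\rangle-\langle iF^{\cS\otimes E}_{jk}\Psi,\Psi\rangle .
\end{equation}

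\begin{lemma}\label{elliptic}
Suppose that on a ball $|\Psi|$ is bounded above and below by positive constants and $|\nabla\Psi|$ is bounded. Then on any smaller ball all derivatives of $A$ and $\Psi$ are bounded in a suitable gauge, in terms of these constants and of $(g,B)$.
\end{lemma}
\begin{proof}
By \eqref{curvature}, $F_A$ is bounded. In Coulomb gauge $A$ is thus bounded in $W^{1,p}$ for all $p<\infty$, and the Dirac equation bounds $\Psi$ in $W^{2,p}_{\rm loc}$. Now \eqref{curvature} bounds $F_A$ in $W^{1,p}_{\rm loc}$, and we iterate.
\end{proof}

\subsection{A conservation law}
Set $u=|\Psi|^2$ and $W_{ljk}=\langle c_{jk}\Psi,\nabla_l\Psi\rangle$. All such quantities are extended by zero over $Z$. In this subsection and the next, the constants in error terms are controlled by the curvatures of $g$ and $B$, and tend to zero with them.

\begin{lemma}
We have $\nabla\Psi\in L^2_{\rm loc}(M)$, and, as distributions on $M$,
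\begin{align}
2\langle\nabla_j\Psi,\nabla_l\Psi\rangle&=\nabla_kW_{ljk}+\tfrac12\nabla_l\nabla_ju+O(u),\label{tensor}\\
\Delta u&=2|\nabla\Psi|^2+O(u).\label{bochner}
\end{align}
For every smooth compactly supported vector field $X$,
\begin{equation}\label{stress}
\int 2\langle\nabla_j\Psi,\nabla_l\Psi\rangle\nabla_jX_l-|\nabla\Psi|^2\operatorname{div}X
=\int O\big(|X||\Psi||\nabla\Psi|+|\nabla X|\,u\big).
\end{equation}
\end{lemma}
\begin{proof}
Off $Z$, \eqref{cjk} gives
\[
\nabla_kW_{ljk}=\langle\nabla_j\Psi,\nabla_l\Psi\rangle+\langle c_{jk}\Psi,\nabla_k\nabla_l\Psi\rangle .
\]
When we commute the two derivatives in the last term, $F_A$ contributes nothing, by the second equation in \eqref{cjk}. Since $c_{jk}$ is skew, that term equals
\[
-\langle\Psi,\nabla_l\nabla_j\Psi\rangle+O(u)=\langle\nabla_j\Psi,\nabla_l\Psi\rangle-\tfrac12\nabla_l\nabla_ju+O(u).
\]
This proves \eqref{tensor} off $Z$. Its trace is \eqref{bochner}, because $W_{jjk}=\frac12\nabla_ku$.

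Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and put $\chi_\epsilon=\chi(u/\epsilon)$. Multiply \eqref{bochner} by $\phi^2\chi_\epsilon$, with $\phi\in C_c^\infty$, and integrate by parts. The term containing $\chi'$ has the favorable sign, so
\[
\int\phi^2\chi_\epsilon|\nabla\Psi|^2\le C\int(\phi^2+|\nabla\phi|^2)\,u .
\]
Thus $\nabla\Psi\in L^2_{\rm loc}$ and $|\Psi|\in W^{1,2}_{\rm loc}$. Both $W$ and $\nabla u$ are bounded by a multiple of $|\Psi||\nabla\Psi|$, and on compact sets
\[
\int|\nabla\chi_\epsilon||\Psi||\nabla\Psi|\le C\int_{\{0<u\le2\epsilon\}}|\nabla\Psi|^2\longrightarrow0 .
\]
Hence \eqref{tensor} and \eqref{bochner} hold across $Z$.

Finally, pair \eqref{tensor} with $\nabla_jX_l$. As $W_{ljk}$ is antisymmetric in $j,k$, the first term on the right only produces the curvature of $g$. The second gives $\frac12\int\Delta u\operatorname{div}X$, up to a term $\int O(|X||\nabla u|)$. Together with \eqref{bochner} this is \eqref{stress}.
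\end{proof}

\subsection{The frequency function}
For $x$ in a compact set and $0<r\le r_0$, with $r_0$ small, define
\[
H(x,r)=\frac1{r^2}\int_{\del B_r(x)}u,\qquad D(x,r)=\frac1r\int_{B_r(x)}|\nabla\Psi|^2,\qquad N(x,r)=\frac{D(x,r)}{H(x,r)} .
\]
Since $\Delta u\ge-Cu$, we have $H(x,s)\le2H(x,r)$ for $s\le r$, and
\begin{equation}\label{sup}
\sup_{B_{r/2}(x)}u\le CH(x,r).
\end{equation}
Put $P=r^{-1}\int_{\del B_r}\langle\Psi,\nabla_{\del_r}\Psi\rangle$. We apply \eqref{bochner} on $B_r$, and \eqref{stress} to cutoffs of the radial field $r\del_r$. For almost every $r$ this yields
\begin{gather*}
P=D+O(r^2H),\qquad rH'=2D+O(r^2H),\\
rD'=2\int_{\del B_r}|\nabla_{\del_r}\Psi|^2+O\big(r^2(D+H)\big).
\end{gather*}
Wherever $H>0$ we conclude that
\begin{equation}\label{monotone}
\frac{rH'}{H}=2N+O(r^2),\qquad
rN'=\frac2{H^2}\Big(H\int_{\del B_r}|\nabla_{\del_r}\Psi|^2-P^2\Big)+O\big(r^2(1+N)\big).
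\end{equation}
The expression in large parentheses is nonnegative by the Cauchy--Schwarz inequality, so $e^{Cr^2}(1+N)$ is nondecreasing.

It follows that if $H(x,r_0)>0$, then $\log H$ cannot tend to $-\infty$ at a smaller positive radius. As $M$ is connected and $Z\ne M$, the function $H$ is everywhere positive. Moreover $N(x,r)$ is bounded for $x$ in a compact set, and the {\bf order} $N_x=\lim_{r\to0}N(x,r)$ exists. We have $H(x,r)=r^{2N_x+o(1)}$, so $N_x\ge\alpha$ at a zero near which $|\Psi|$ is $\alpha$-H\"older. Integrating \eqref{monotone} from $r$ to $r_0$ also gives
\begin{equation}\label{decay}
H(x,r)\le Cr^{2\gamma}\qquad\text{if } N(x,r)\ge\gamma\ \text{ or }\ N_x\ge\gamma .
\end{equation}

For flat data there are no error terms. If then $N(0,r)\equiv\gamma>0$, equality holds in the Cauchy--Schwarz inequality, and $\Psi$ is a cone of degree $\gamma$.

\subsection{Compactness and tangent cones}
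\begin{proposition}\label{compactness}
Let $\Psi_j$ be Fueter sections on balls exhausting $\RR^3$, with $n$ fixed and $(g_j,B_j)$ converging smoothly on compact sets to the flat data. Suppose that $H_j(0,1)=1$, that $\limsup_jN_j(0,r)\le\Lambda$ for all $r$, and that every zero of every $\Psi_j$ has order at least $\alpha>0$. Then, along a subsequence, there is a Fueter section $\Phi$ on $\RR^3$ such that $|\Psi_j|\to|\Phi|$ locally uniformly, $\Psi_j\to\Phi$ smoothly off the zero set of $\Phi$, and $N_j(0,r)\to N(0,r)$ for all $r$.
\end{proposition}
\begin{proof}
We work on a fixed compact set, with $j$ large. By \eqref{monotone} and \eqref{sup}, the functions $|\Psi_j|$ are locally uniformly bounded. We drop the index $j$.

We first claim that there is an $\epsilon>0$, depending only on $\alpha$, such that for $r\le1$
\begin{equation}\label{epsreg}
N(x,4r)\le\epsilon\quad\Longrightarrow\quad \Psi(x)\ne0\ \text{ and }\ |\nabla\Psi|(x)\le|\Psi|(x)/r .
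\end{equation}
Apply the Poincar\'e and trace inequalities to $|\Psi|$ on $B_{4r}(x)$. For small $\epsilon$ they give $H(y,r)\ge\frac12H(x,4r)$ for all $y\in\overline B_{2r}(x)$. Hence $N(y,r)\le8\epsilon$, and so $N(y,s)\le9\epsilon$ for all $s\le r$. If $9\epsilon<\alpha$, there are no zeros in $\overline B_{2r}(x)$.

Following Schoen \cite{Schoen}, choose $y$ in this ball to maximize
\[
(2r-\operatorname{dist}(x,y))\,|\nabla\Psi|(y)/|\Psi|(y),
\]
and suppose that the maximum exceeds $1$. Put $s=|\Psi|(y)/|\nabla\Psi|(y)$. Then $s<2r$, and $|\nabla\Psi|\le2|\Psi|/s$ on $B_{s/2}(y)$. After rescaling so that $s=|\Psi|(y)=1$, Lemma \ref{elliptic} bounds $\nabla^2\Psi$ near $y$, while $|\nabla\Psi|(y)=1$. Thus $N(y,s/2)$ is at least a universal positive constant. This is impossible for small $\epsilon$, and \eqref{epsreg} follows.

Given $x\notin Z$, let $r$ be the largest number in $(0,1]$ with $N(x,4r)\le\epsilon$. Between the radii $4r$ and $4$ the frequency is at least $\epsilon$, so $|\Psi|(x)\le Cr^\epsilon$. By \eqref{epsreg},
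\[
|\nabla\Psi|\le C|\Psi|^{1-1/\epsilon}.
\]
The functions $|\Psi_j|^{1/\epsilon}$ are therefore locally uniformly Lipschitz. The Arzel\`a--Ascoli theorem and Lemma \ref{elliptic} produce the limit $\Phi$, which is nonzero because $H(0,1)=1$.

Finally, $\log H_j\to\log H$. Up to errors tending to zero, the derivatives of $\log H_j$ with respect to $\log r$ are monotone and equal to $2N_j$. They therefore converge to the continuous function $2N$.
\end{proof}

The proposition applies to normalized rescalings of a fixed Fueter section about points $x_j$ in a compact set, at scales $r_j\to0$. If $x_j=x\in Z$ is fixed, the limit has constant frequency $N_x$. It is thus a cone of degree $N_x$, called a {\bf tangent cone} at $x$.

\section{Analysis of $\Psi$ when it is homogeneous}
In this section $\Phi$ is a cone of degree $\gamma$, and $\lambda=\gamma+1$. With $\cS=\CC^2$, the Dirac equation reads
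\begin{equation}\label{pauli}
\begin{pmatrix}\nabla_3&\nabla_1-i\nabla_2\\ \nabla_1+i\nabla_2&-\nabla_3\end{pmatrix}\begin{pmatrix}\phi_1\\ \phi_2\end{pmatrix}=0 .
\end{equation}

\subsection{Cones which vanish along a ray}
\begin{proposition}\label{ray}
If $\Phi$ vanishes at a point of $S^2$, then $\gamma\ge1/2$.
\end{proposition}
\begin{proof}
We may assume that the point is $e=(0,0,1)$. Since $H(e,r)\le Cr^{2\gamma}$ for large $r$, monotonicity gives $N_e\le\gamma$. The rescalings $\Phi_r(y)=\Phi(e+ry)$ satisfy $\nabla_{e+ry}\Phi_r=r\gamma\Phi_r$. Hence a tangent cone $\Phi'=(\phi_1',\phi_2')$ at $e$ satisfies $\nabla_3\Phi'=0$.

The $n\times n$ matrix $\phi_1'(\phi_2')^*$ is gauge invariant, is independent of $x_3$, and has norm $\frac12|\Phi'|^2$. By \eqref{pauli} it is holomorphic in $x_1+ix_2$ wherever it is nonzero, and so everywhere, by Rad\'o's theorem. It vanishes at the origin, so $2N_e\ge1$.
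\end{proof}

\subsection{The equation on the sphere}
From now on $\Phi$ has no zeros on $S^2$. By \eqref{horizontal} and \eqref{curvature}, $F_A(\del_\rho,\cdot)=0$, so $L$, $A$ and $\rho^{-\gamma}\Phi$ are pulled back from the sphere. We use the stereographic coordinate $z$ for which
\[
x_1+ix_2=\frac{2z}{h},\qquad x_3=\frac{1-|z|^2}{h},\qquad h=1+|z|^2 .
\]
The vectors $s_+=h^{-1/2}(1,z)$ and $s_-=h^{-1/2}(-\zb,1)$ span the eigenbundles $\cS_+$ and $\cS_-$ of radial Clifford multiplication. These have degrees $-1$ and $+1$ respectively. In a local unitary trivialization of $L$, write
\[
\Phi=\rho^\gamma(s_+\otimes a+s_-\otimes b).
\]
Here $a$ and $b$ are orthogonal vectors in $\CC^n$ of equal, nonzero length. At $z=0$, equation \eqref{pauli} becomes
\begin{equation}\label{pole}
\nabla_\zb a=\lambda b,\qquad \nabla_zb=-\lambda a .
\end{equation}

Let $\ell_+,\ell_-\subset\CC^n$ be the lines spanned by $a$ and $b$. They form smooth line bundles over the whole sphere. Since $\cS_\pm\otimes\ell_\pm\otimes L$ have nowhere vanishing sections,
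\begin{equation}\label{degrees}
\deg\ell_+=1-d,\qquad \deg\ell_-=-1-d .
\end{equation}
Any point can be rotated to $z=0$, so \eqref{pole} has the following consequence everywhere:
\begin{equation}\label{pair}
\begin{gathered}
\del_\zb\,\ell_+\subset\ell_+\oplus\ell_-,\qquad \del_z\,\ell_-\subset\ell_+\oplus\ell_-,\\
\text{and both off-diagonal components have norm } U:=\lambda/h .
\end{gathered}
\end{equation}

Complex conjugation on $\CC^n\otimes L$, combined with the quaternionic structure of $\cS$, takes cones to cones. It replaces $\ell_\pm$ by $\overline{\ell_\mp}$ and $d$ by $-d$. This is the conjugation meant in Theorem \ref{cones}.

\subsection{The monopole cones}
Let $m\ge2$, and let $E=\operatorname{Sym}^m\CC^2$ with its standard orthonormal weight basis $f_0,\dots,f_m$. With $e_1,e_2$ the basis of $\CC^2$, the vector
\[
-e_1\otimes f_1+e_2\otimes f_0\in\CC^2\otimes E
\]
is a weight vector on which $\mu$ vanishes. Translating its span by $\mathrm{SU}(2)$ gives a line subbundle $L^{-1}\subset\CC^2\otimes E$ over $S^2$, which we equip with the induced connection. Define $\Phi_m$ to be $\rho^{\sqrt m-1}$ times the tautological unit section of $\CC^2\otimes E\otimes L$.

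\begin{proposition}
$\Phi_m$ is a cone of degree $\sqrt m-1$ and charge $m-1$.
\end{proposition}
\begin{proof}
By equivariance it is enough to check \eqref{pole} at $z=0$. Apply the element of $\mathrm{SU}(2)$ with columns $s_+,s_-$ to the vector above. Up to a common constant and errors $O(|z|^2)$, we get
\[
a=-f_1+\sqrt m\,\zb f_0-\sqrt{2m-2}\,zf_2,\qquad b=f_0+\sqrt m\,zf_1 .
\]
In this trivialization the connection form vanishes at $z=0$, because distinct weight spaces are orthogonal. So \eqref{pole} holds with $\lambda=\sqrt m$. The bundle $\ell_-$ is $\cS_+^{\otimes m}$, which has degree $-m$, and \eqref{degrees} gives $d=m-1$.
\end{proof}

\begin{remark}
The components of $\Phi_m$ are the classical solutions of the Dirac equation in the field of a magnetic monopole, see \cite{KYG}. The point is that a full $\mathrm{SU}(2)$ multiplet of them satisfies $\mu=0$. Irrational degrees of a similar origin occur for harmonic maps into cones, as in the setting of \cite{Lin}.
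\end{remark}

\subsection{The structure equations}
Let $V$ be the orthogonal complement of $\ell_+\oplus\ell_-$ in $\CC^n$. In this subsection and the next, $\nabla$ denotes the direct sum of the connections induced on $\ell_+$, $\ell_-$ and $V$. We write $(\cdot,\cdot)$ for the Hermitian product, linear in the first entry. Then
\[
\del_z=\nabla_z+\Theta,\qquad \del_\zb=\nabla_\zb-\Theta^*
\]
for an off-diagonal endomorphism $\Theta$. By \eqref{pair}, for suitable local unit sections $p$ of $\ell_+$ and $q$ of $\ell_-$, and for $v\in V$,
\begin{equation}\label{theta}
\begin{aligned}
\Theta p&=\tau q+\xi, & \Theta q&=-Up, & \Theta v&=-(v,\eta)\,q,\\
\Theta^*p&=-Uq, & \Theta^*q&=\bar\tau p-\eta, & \Theta^*v&=(v,\xi)\,p .
\end{aligned}
\end{equation}
We regard $\tau$, $\xi$ and $\eta$ as local sections of $\operatorname{Hom}(\ell_+,\ell_-)$, $\operatorname{Hom}(\ell_+,V)$ and $\operatorname{Hom}(\ell_-,V)$, and differentiate them accordingly. The forms $\tau\,dz$, $\xi\,dz$ and $\eta\,d\zb$ are globally defined.

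Put $K=[\nabla_z,\nabla_\zb]$. The identity $[\del_z,\del_\zb]=0$ says that
\[
K-\nabla_z\Theta^*-\nabla_\zb\Theta-[\Theta,\Theta^*]=0 .
\]
Its diagonal blocks give
\begin{equation}\label{gauss}
\begin{gathered}
(Kp,p)=U^2-|\tau|^2-|\xi|^2,\qquad (Kq,q)=|\tau|^2+|\eta|^2-U^2,\\
(Kv,v)=|(v,\xi)|^2-|(v,\eta)|^2 .
\end{gathered}
\end{equation}
The blocks from $\ell_+$ and $\ell_-$ to $V$ give
\begin{equation}\label{codazzi}
\nabla_\zb\xi=-\tau\eta,\qquad \nabla_z\eta=\bar\tau\xi .
\end{equation}
This is again a Dirac system, with $\tau$ in the role of the eigenvalue.

Write $\|\cdot\|^2=\pi^{-1}\int_\CC|\cdot|^2$, using Lebesgue measure, so that $\|U\|^2=\lambda^2$. The degree of a line bundle is $\pi^{-1}\int_\CC K$. Comparing \eqref{gauss} with \eqref{degrees}, we obtain
\begin{equation}\label{plucker}
\|\tau\|^2+\|\xi\|^2=\lambda^2-1+d,\qquad \|\tau\|^2+\|\eta\|^2=\lambda^2-1-d .
\end{equation}

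\begin{proposition}\label{charge}
We have $\lambda^2\ge1+|d|$. If equality holds, then $\Phi$ agrees with $\Phi_{|d|+1}$ up to the symmetries listed in Theorem \ref{cones}.
\end{proposition}
\begin{proof}
The inequality is immediate from \eqref{plucker}. In the case of equality $d\ne0$, since $\lambda>1$, and after conjugation we may assume $d>0$. Then $\tau=\eta=0$. Thus $\ell_-$ is a holomorphic curve in $\mathbb{CP}^{n-1}$, with induced metric $m\,h^{-2}|dz|^2$, where $m=d+1$.

The same is true of the curve $\ell_-$ associated with $\Phi_m$. By Calabi's rigidity theorem \cite{Calabi}, two holomorphic curves which induce the same metric differ by a unitary isomorphism of their linear spans. So we may assume that the two curves agree.

The second equation in \eqref{pole} determines $a$ from $b$, since $-\lambda a$ is the component of $\del_zb$ orthogonal to $b$. Hence $\Phi$ and $\Phi_m$ span the same line in $\CC^2\otimes\CC^n$ at each point. By \eqref{horizontal} they have the same $(L,A)$, and $\Phi=w\Phi_m$ for a positive function $w$. The Dirac equation forces $dw=0$.
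\end{proof}

\subsection{The lower bound for the degree}
Put $R=|\xi|^2+|\eta|^2$.

\begin{lemma}\label{flat}
If $R\equiv0$, then $\gamma\ge1$.
\end{lemma}
\begin{proof}
In this case $\ell_+\oplus\ell_-$ is a constant plane, so we may take $n=2$. Then $\Phi$ is pointwise a multiple of a unitary $2\times2$ matrix. In a local gauge with $\det\Phi>0$, it takes values in the real span of $\mathrm{SU}(2)$, and \eqref{horizontal} shows that the connection form vanishes. So $A$ is flat on the simply connected space $\RR^3\setminus\{0\}$. Thus $\Phi$ is an ordinary harmonic function there, homogeneous of positive degree, and hence a polynomial.
\end{proof}

\begin{proposition}\label{key}
If $R\not\equiv0$, then $R$ has only isolated zeros and
\[
3\lambda^2\ \ge\ 6+2\|\tau\|^2+\frac4\pi\int_\CC\frac{|\xi|^2|\eta|^2}{R}.
\]
\end{proposition}
\begin{proof}
By \eqref{codazzi}, the pair $(\xi,\bar\eta)$ locally solves a real-linear Cauchy--Riemann system with smooth coefficients. By the Carleman similarity principle \cite[\S2]{FHS}, a solution of such a system on a connected surface either vanishes identically or has isolated zeros.

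We now compute the Laplacian of $R$. The two terms containing $\tau$ cancel in the first derivative, which leaves
\begin{equation}\label{dR}
\del_zR=(\nabla_z\xi,\xi)+(\eta,\nabla_\zb\eta).
\end{equation}
Differentiating \eqref{codazzi} gives
\[
\nabla_\zb\nabla_z\xi=-(\nabla_z\tau)\eta-|\tau|^2\xi-K\xi,\qquad
\nabla_z\nabla_\zb\eta=\overline{(\nabla_z\tau)}\,\xi-|\tau|^2\eta+K\eta .
\]
The terms containing $\nabla_z\tau$ cancel in turn when we differentiate \eqref{dR}, so
\[
\del_\zb\del_zR=|\nabla_z\xi|^2+|\nabla_\zb\eta|^2-|\tau|^2R-(K\xi,\xi)+(K\eta,\eta).
\]
Here $K$ is the curvature of the relevant Hom bundle. By \eqref{gauss},
\begin{align*}
(K\xi,\xi)&=2|\xi|^4-|(\xi,\eta)|^2+(|\tau|^2-U^2)|\xi|^2,\\
-(K\eta,\eta)&=2|\eta|^4-|(\xi,\eta)|^2+(|\tau|^2-U^2)|\eta|^2 .
\end{align*}
Also $|\del_zR|^2\le R\,(|\nabla_z\xi|^2+|\nabla_\zb\eta|^2)$, by \eqref{dR}. Hence, where $R>0$,
\[
\del_\zb\del_z\log R\ \ge\ U^2-2|\tau|^2-2R+\frac{4|\xi|^2|\eta|^2}{R}.
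\]

The function $\widehat R=h^2R$ is smooth on all of $S^2$, and $\del_\zb\del_z\log h^2=2h^{-2}$. For $\epsilon>0$ it follows that, where $R>0$,
\[
\del_\zb\del_z\log(\widehat R+\epsilon)\ \ge\ \frac{\widehat R}{\widehat R+\epsilon}
\Big(\frac{\lambda^2+2}{h^2}-2|\tau|^2-2R+\frac{4|\xi|^2|\eta|^2}{R}\Big).
\]
The left side has integral zero. Letting $\epsilon\to0$, we find
\[
\lambda^2+2+\frac4\pi\int_\CC\frac{|\xi|^2|\eta|^2}{R}\ \le\ 2\|\tau\|^2+2\|\xi\|^2+2\|\eta\|^2 .
\]
By \eqref{plucker}, the right side equals $4\lambda^2-4-2\|\tau\|^2$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}]
The inequalities follow from Propositions \ref{ray}, \ref{charge} and \ref{key} and Lemma \ref{flat}, and the cones $\Phi_m$ attain equality. In view of Proposition \ref{charge}, it remains to show that $\lambda^2=2$ implies $\lambda^2=1+|d|$.

If $\lambda^2=2$, then $R\not\equiv0$, and Proposition \ref{key} gives $\tau\equiv0$ and $|\xi||\eta|\equiv0$. By \eqref{codazzi}, $\xi$ and $\bar\eta$ are now holomorphic, so one of them vanishes identically. The corresponding identity in \eqref{plucker} gives $\lambda^2=1+|d|$.
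\end{proof}

\section{Analysis of $\Psi$ on a general three-manifold}

\subsection{The order of vanishing}
\begin{corollary}\label{order}
Every zero $x$ of a Fueter section has order $N_x\ge\gamma_*$. If $N_x<1/2$, then $x$ is an isolated zero. If $N_x=\gamma_*$, then $L$ has degree $\pm1$ on small spheres about $x$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{cones} to a tangent cone at $x$; this gives the first and last statements. If zeros $x_j\ne x$ converge to $x$, then a tangent cone taken along the scales $\operatorname{dist}(x,x_j)$ vanishes somewhere on $S^2$, and so $N_x\ge1/2$.
\end{proof}

Together with \eqref{sup} and \eqref{decay}, this shows that on compact sets
\begin{equation}\label{dist}
|\Psi|\le C\operatorname{dist}(\cdot,Z)^{\gamma_*}.
\end{equation}

\subsection{The gradient estimate}
The bound \eqref{dist} does not control $\Psi$ near points where it almost vanishes. To reach the exponent $\gamma_*$ itself at such points, we use the fact that the extremal cone is charged.

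\begin{proof}[Proof of \eqref{gradient}]
Note that $1/\gamma_*=1+\sqrt2$. If \eqref{gradient} fails, there are points $x_j\notin Z$ in a compact set such that
\begin{equation}\label{contra}
s_j^{-\gamma_*}|\Psi|(x_j)\to\infty,\qquad\text{where } s_j=\frac{|\Psi|(x_j)}{|\nabla\Psi|(x_j)} .
\end{equation}
In particular $s_j\to0$. Rescale about $x_j$ at scale $s_j$. Proposition \ref{compactness} gives a limit $\Phi$ on $\RR^3$ with bounded frequency. Let $\gamma$ be the limit of its frequency $N_\Phi(0,r)$ as $r\to\infty$.

If $\gamma=0$, then $\Phi$ is parallel and nowhere zero. The convergence is then smooth near the origin, and the choice of $s_j$ gives $|\nabla\Phi|(0)=|\Phi|(0)$, which is absurd. So $\gamma>0$. By Corollary \ref{order}, Proposition \ref{compactness} applies to rescalings of $\Phi$ at scales tending to infinity. It yields a cone $\Phi_\infty$ of degree $\gamma$, and hence $\gamma\ge\gamma_*$.

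Suppose that $\gamma>\gamma_*$. Choose $T$ with $N_\Phi(0,T)>\gamma_*$. Then $N(x_j,Ts_j)\ge\gamma_*$ for large $j$, and \eqref{decay} and \eqref{sup} give $|\Psi|(x_j)\le C(Ts_j)^{\gamma_*}$. This contradicts \eqref{contra}.

Suppose instead that $\gamma=\gamma_*$. By Theorem \ref{cones}, $\Phi_\infty$ has no zeros on $S^2$ and has charge $\pm1$. So for some $T$, the section $\Phi$ has no zeros on $\del B_T$, and its line bundle has degree $\pm1$ there. For large $j$, the same holds for $\Psi$ on $\del B_{Ts_j}(x_j)$. The bundle $L$ cannot extend over this ball, which must therefore meet $Z$. Now \eqref{dist} gives $|\Psi|(x_j)\le C(Ts_j)^{\gamma_*}$, again contradicting \eqref{contra}.
\end{proof}

By \eqref{gradient}, the continuous function $|\Psi|^{1+\sqrt2}$ has locally bounded gradient off its zero set. It is thus locally Lipschitz, and $|\Psi|$ is locally H\"older continuous with exponent $\gamma_*$.

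\subsection{Examples on closed manifolds}
We complete the proof of Theorem \ref{main}. It suffices to treat $n=3$, since one may add a trivial summand to $E$. Choose a metric which is Euclidean on some ball, take $E=\CC^3$, and trivialize $\cS$ by a frame which is parallel on that ball. Fix two points $x_\pm$ in the ball. Near $x_+$ let $(L,A,\Psi)$ be given by $\Phi_2$, and near $x_-$ by its conjugate.

The space of lines in $\CC^2\otimes\CC^3$ on which $\mu$ vanishes is a free $\mathrm U(1)$ quotient of the Stiefel manifold $V_2(\CC^3)\cong\mathrm{SU}(3)$. It is therefore simply connected, and the degree of the tautological bundle identifies its second homotopy group with $\ZZ$. The two charges sum to zero. Hence the line spanned by $\Psi$ extends smoothly to $M\setminus\{x_\pm\}$, and may be taken constant outside the ball. This extends $L$. Extend $|\Psi|$ as a positive function, and extend $A$ arbitrarily.

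We now have $\mu(\Psi)=0$ everywhere, and $\Dirac_A\Psi$ vanishes near $x_\pm$. Moreover
\[
2\langle\Dirac_A\Psi,i\Psi\rangle=\nabla_j\langle c_j\Psi,i\Psi\rangle=0 .
\]
We claim that at each point of $M\setminus\{x_\pm\}$, the image of the real-linear map
\[
\mathfrak u(3)^{\oplus3}\ni(\beta_1,\beta_2,\beta_3)\longmapsto (c_j\otimes\beta_j)\Psi
\]
is the orthogonal complement of $i\Psi$. In a suitable unitary frame of $E$, $\Psi$ is a positive multiple of the $2\times3$ matrix $(I\ \ 0)$. The last column of an element of the image is then arbitrary. Independently of it, the $2\times2$ block ranges over the real span of $\mathfrak{su}(2)\cdot\mathfrak u(2)$. This span is $\RR I\oplus\mathfrak{su}(2)\oplus i\,\mathfrak{su}(2)$, the complement of $iI$, which proves the claim.

Since this map has constant rank, there is a smooth $\mathfrak u(3)$-valued $1$-form $\beta$, vanishing near $x_\pm$, with $(c_j\otimes\beta_j)\Psi=-\Dirac_A\Psi$. Add the central part of $\beta$ to $A$, and let $B$ be the $\mathrm{SU}(3)$ connection given by its trace-free part. Then $B$ is smooth on $M$, and $\Psi$ is a Fueter section with $|\Psi|=\operatorname{dist}(\cdot,x_\pm)^{\gamma_*}$ near its two zeros. \qed

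\begin{remark}
These zeros are topologically stable. Any Fueter section which is uniformly close to $\Psi$ modulo gauge, for any metric and connection, has a line bundle of degree $\pm1$ on a small sphere about $x_\pm$. It must therefore vanish inside that sphere.
\end{remark}

\section{Limits of Seiberg--Witten monopoles}
We end with the setting of \cite{HW}. There the line bundle $L$ is given on all of $M$, so it has degree zero on the boundary of any ball. This excludes the extremal cone.

\begin{corollary}
For each $n$ there is a $\gamma_n>\sqrt2-1$ with the following property. If $\Psi$ is a Fueter section whose line bundle extends over $Z$, then $|\Psi|^{1/\gamma_n}$ is locally Lipschitz, and so $|\Psi|\in C^{0,\gamma_n}_{\rm loc}$. This applies in particular to every limit of a diverging sequence of Seiberg--Witten monopoles with $n$ spinors.
\end{corollary}
\begin{proof}
Call a Fueter section on $\RR^3$ neutral if its line bundle has degree zero on every round sphere which avoids its zero set. Limits of rescalings of $\Psi$ are neutral, and neutrality is preserved under the convergence in Proposition \ref{compactness}.

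Suppose that there were neutral cones with degrees tending to $\gamma_*$. By Corollary \ref{order} and Proposition \ref{compactness}, a subsequence would converge, after normalization, to a neutral cone of degree $\gamma_*$. This contradicts Theorem \ref{cones}. Hence there is a $\gamma_n\in(\gamma_*,1/2)$ which is strictly smaller than the degree of every neutral cone.

Now repeat the proof of \eqref{gradient} with $\gamma_n$ in place of $\gamma_*$. The cone $\Phi_\infty$ is neutral, so only the case $\gamma>\gamma_n$ occurs.
\end{proof}

By Proposition \ref{ray} and the proof above, every exponent below $1/2$ would be admissible here if all cones of charge zero had degree at least $1/2$. We do not know whether this is so.

\end{document}
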